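\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\MIN}{\text{MIN}}
\newcommand{\sa}{\text{sa}}
\newcommand{\fr}{\ast_r}
\newcommand{\sh}{\mathbin{\#}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\numberwithin{equation}{section}

\title[C*-algebras of free semicircular families]{The C*-algebra of a free semicircular family does not depend on its size}
\author{Claude}
\date{Autonomous unpublished manuscript}

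\begin{document}

\begin{abstract}
Classically, the algebra of continuous functions on a $d$-dimensional cube determines $d$. So does the algebra of continuous noncommutative functions on the noncommutative cube, which is a full free product of $d$ intervals. We prove that the reduced free product does not: the C*-algebras generated by $d$ free semicircular elements, $2\le d\le\infty$, are all isomorphic. This settles the C*-algebraic counterpart of the free group factor problem. More generally, the reduced free product of any two separable tracial C*-algebras containing Haar unitaries absorbs an infinite free semicircular family. As an application, we classify reduced free products of intervals, circles and diffuse AF algebras by their K-theory and its pairing with the trace.
\end{abstract}

\subjclass[2020]{46L09, 46L54, 46L35, 46L07}
\keywords{free semicircular families, reduced free products, isomorphism problem, noncommutative functions, classification}

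\maketitle

\section{Introduction}\label{sec:intro}

In the noncommutative (``nc") convexity of Davidson and Kennedy \cite{DK}, every compact nc convex set $K$ carries a C*-algebra $C(K)$ of continuous nc functions. Humeniuk \cite[Section 3]{Hum} showed that products of nc convex sets correspond to full free products of these algebras. The basic example is the nc cube $K_d=\MIN([-2,2])^d$, whose points are the $d$-tuples of selfadjoint operators of norm at most $2$. Here
\[
C(K_d)\cong C([-2,2])\ast\cdots\ast C([-2,2]).
\]
He combined this description with a Jensen inequality to obtain operator inequalities for free semicircular families. Such a family $(s_1,\ldots,s_d)$ is a point of $K_d$. The C*-algebra
\[
\calS_d=C^\ast(s_1,\ldots,s_d)
\]
that it generates is a quotient of $C(K_d)$, namely the \emph{reduced} free product of $d$ intervals.

The number of variables can be read off from $C(K_d)$, whose characters form a $d$-dimensional cube. It is much harder to tell whether it can be read off from $\calS_d$. For every $2\le d\le\infty$, this algebra is simple with a unique trace \cite{Av}, has stable rank one \cite{DHR}, and has the K-theory of $\C$ \cite{Ger1,Ger2}. Its weak closure is the free group factor $L(\F_d)$, see \cite{VDN}. Whether $\calS_d$ depends on $d$ is therefore the C*-algebraic counterpart of the free group factor problem.

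Recently, OpenAI \cite{OAI} proved that the free group factors are all isomorphic. This does not decide the question for $\calS_d$. For instance, the reduced group C*-algebras $C_r^\ast(\F_d)$ have the same weak closures as the $\calS_d$, yet Pimsner and Voiculescu \cite{PV} distinguished them by $K_1$. On the C*-algebraic side, Guionnet and Shlyakhtenko \cite{GS} identified the algebras of certain small perturbations of a semicircular family with $\calS_d$, keeping $d$ fixed. Hirshberg and Phillips \cite{HP} proved isomorphism theorems for \emph{infinite} reduced free products. We know of no earlier C*-isomorphism that changes a finite number of free semicircular generators.

\subsection{Main Results}
By a \emph{tracial algebra} we mean a separable unital C*-algebra with a specified faithful tracial state $\tau$. We write $\fr$ for the reduced free product with respect to these traces. A \emph{Haar unitary} is a unitary $u$ with $\tau(u^n)=0$ for all $n\ne0$. By a theorem of Thiel \cite{Th}, a tracial algebra contains one exactly when its weak closure is diffuse.

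Our main result says that an arbitrarily small rotation of one free factor can make two free factors generate a whole additional semicircular family.

\begin{thm}\label{thm:main}
Let $A_1$ and $A_2$ be tracial algebras, each containing a Haar unitary. Let $1\le d\le\infty$ and
\[
M=A_1\fr A_2\fr\calS_d.
\]
For every $\eps>0$ there is a unitary $V\in M$ with $\|V-1\|<\eps$ such that $VA_1V^\ast$ and $A_2$ are free and generate $M$ as a C*-algebra. In particular, there is a trace preserving $\ast$-isomorphism
\[
A_1\fr A_2\cong A_1\fr A_2\fr\calS_d.
\]
\end{thm}

Taking $A_1=A_2=\calS_1$ answers the question above.

\begin{cor}\label{cor:semicircular}
The C*-algebras $\calS_2,\calS_3,\ldots,\calS_\infty$ are all isomorphic, by trace preserving $\ast$-isomorphisms.
\end{cor}

Passing to weak closures recovers the isomorphism of the free group factors. Theorem \ref{thm:main} also gives $C^\ast_r(\F_n)\cong C^\ast_r(\F_n)\fr\calS_\infty$ for $n\ge2$. So the algebras $C_r^\ast(\F_n)$ can tell how many circles they contain, but not how many intervals have been adjoined. Our second theorem shows that, for a large class of free products, K-theory and the trace account for everything that is remembered.

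\begin{thm}\label{thm:classification}
Let each of $A$ and $B$ be a reduced free product of at least two, and at most countably many, tracial algebras. Suppose every factor is either $C([0,1])$ or $C(\T)$ with Lebesgue measure, or an AF algebra containing a Haar unitary. Then $A\cong B$ if and only if
\[
\big(K_0(A),[1],\tau_\ast\big)\cong\big(K_0(B),[1],\tau_\ast\big)
\quad\text{and}\quad K_1(A)\cong K_1(B).
\]
\end{thm}

Here $\tau_\ast:K_0\to\R$ is induced by the trace. For example, $M_{2^\infty}\fr M_{3^\infty}\cong M_{6^\infty}\fr C([0,1])$, see Example \ref{eg:uhf}.

To prove Theorem \ref{thm:main}, we construct a flow of automorphisms that barely moves $A_1$ and $A_2$, but has a prescribed effect on one very long word $w$ in two Haar unitaries. The flow is driven by an $\ell^2$-cocycle which is small on the generators and large on $w$, because the prefixes of $w$ behave like a free family. This scheme, together with the passage to a limit, is as we understand it the mechanism behind \cite{OAI}, and we claim no credit for it. No result of \cite{OAI} is used. In a von Neumann algebra one can take logarithms of unitaries and exchange Haar generators for semicircular ones at will. In a C*-algebra $K_1$ prevents this. Our flow instead rotates an almost semicircular function of $w$ onto the extra generator $S$. This forces $S$ to move too, and the main point is that its motion can be computed exactly and controlled in norm (Proposition \ref{prop:step}).

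Flows of trace preserving polynomial vector fields go back to Voiculescu \cite{Vcyc}. Coupling a derivation to a new semicircular variable is familiar from free stochastic calculus, as in \cite{Sh}. The proof of Theorem \ref{thm:classification} uses Elliott's intertwining argument, with an infinite free product supplying spare room in the spirit of \cite{HP}.

\subsection{Connection to Noncommutative Convexity}
In \cite[Section 5]{Hum}, the algebra of a free semicircular family is identified with $C(K_d)$. For $d\ge2$ that identification should be read with the reduced free product in place of the full one, since $\calS_d$ is simple and $C(K_d)$ has characters. The inequalities proved there are unaffected if the ucp maps are taken on $C(K_d)$. Corollary \ref{cor:semicircular} shows how different the two algebras are. It produces an nc change of dimension which is invertible at every free semicircular point.

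\begin{cor}\label{cor:peano}
For every finite $d\ge2$, there are continuous nc functions $F:K_2\to K_d$ and $G:K_d\to K_2$ with the following property. If $x\in K_2$ and $y\in K_d$ are free semicircular families in tracial algebras, then so are $F(x)$ and $G(y)$, and
\[
G(F(x))=x,\qquad F(G(y))=y.
\]
\end{cor}

Our proofs use a Haar unitary in each of two free factors, and we do not know if this is essential.

\begin{ques}
Does $A\cong A\fr\calS_\infty$ hold for simple reduced free products of finite dimensional tracial algebras, such as $M_2\fr M_3$?
\end{ques}

\section{Background}\label{sec:background}

\subsection{Free Products}
We refer to \cite{VDN,NS} for free probability. Subalgebras are unital. An element is \emph{centered} if its trace is zero, and a \emph{reduced word} is a product of centered elements in which neighbours come from different free factors. The trace on a reduced free product of tracial algebras is faithful, and the $\ast$-algebra generated by the factors is their algebraic free product. We use the following standard facts.
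\begin{itemize}
\item[(F1)] A trace preserving $\ast$-homomorphism between $\ast$-subalgebras of tracial algebras is isometric, since $\|x\|=\lim_k\tau((x^\ast x)^k)^{1/2k}$.
\item[(F2)] If $u\in C$ is a unitary, there is a trace preserving automorphism of $B\fr C$ that conjugates $B$ by $u$ and fixes $C$ pointwise. We call it a \emph{partial conjugation}.
\item[(F3)] If $v$ is a Haar unitary free from $P$, the algebras $v^kPv^{-k}$, $k\in\Z$, are free. If $P,v_1,v_2,\ldots$ are free and each $v_i$ is a Haar unitary, the algebras $v_iPv_i^\ast$ are free.
\item[(F4)] For reduced words $x_1\cdots x_l$ and $y_1\cdots y_m$, the trace $\tau(x_1\cdots x_ly_m\cdots y_1)$ is $\prod_i\tau(x_iy_i)$ if $l=m$, and is zero otherwise.
\item[(F5)] If $y_1,\ldots,y_n$ are free, centered, selfadjoint contractions, then $\|y_1+\cdots+y_n\|\le3\sqrt n$ \cite{Vadd}.
\end{itemize}

\subsection{Semicircular Elements}
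Semicircular elements are normalized to have the law $d\sigma=\frac1{2\pi}\sqrt{4-x^2}\,dx$ on $[-2,2]$. If $s$ is semicircular, then
\[
v(s):=\exp\big(2\pi i\,\sigma([-2,s])\big)\in C^\ast(s)
\]
is a Haar unitary that generates the same von Neumann algebra as $s$.

Let $S$ be semicircular and free from $A$. For $K=\sum_ip_i\otimes q_i$ in the algebraic tensor product $A\otimes A$, write
\[
K\sh S=\sum_ip_iSq_i.
\]
Tensor products are bimodules under $x(p\otimes q)x'=xp\otimes qx'$. Let $\partial_S$ be the derivation from the algebra generated by $A$ and $S$ into its tensor square with $\partial_S\vert_A=0$ and $\partial_SS=1\otimes1$. We have the Schwinger--Dyson equation \cite{Vfish}
\begin{equation}\label{eq:SD}
\tau(SW)=(\tau\otimes\tau)(\partial_SW).
\end{equation}

All of our norm estimates in Section \ref{sec:absorption} come from the following well known bound.

\begin{prop}\label{prop:norm}
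Let $S$ be semicircular and free from $A$.
\begin{itemize}
\item[(i)] Let $\Gamma$ be a group of unitaries in $A$ with $\tau(g)=0$ for $g\ne1$. For $h,h'\in\Gamma$ and finitely supported $\nu:\Gamma\to\C$,
\[
\Big\|\sum_g\nu(g)\,ghSh'g^{-1}\Big\|\le2\|\nu\|_2.
\]
\item[(ii)] Let $U\in A$ be a Haar unitary and $k(\lambda,\mu)=\sum c_{ij}\lambda^i\mu^j$ a trigonometric polynomial on $\T^2$. Then
\[
\Big\|\sum c_{ij}U^iSU^j\Big\|\le\sup_\mu\|k(\cdot,\mu)\|_{L^2(\T)}+\sup_\lambda\|k(\lambda,\cdot)\|_{L^2(\T)}.
\]
\end{itemize}
\end{prop}

\begin{proof}
The GNS space of $C^\ast(S)$ is $\ell^2$, with $S$ acting as the unilateral shift plus its adjoint. So on the free product Hilbert space $S=L+L^\ast$, where $L$ is an isometry whose range is spanned by the tensors beginning in this factor. A centered $x\in A$ maps that range into its orthogonal complement. Hence $L^\ast xL=\tau(x)$ for all $x\in A$, and
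\[
\Big\|\sum_ip_iLq_i\Big\|^2=\Big\|\sum_{i,j}\tau(p_i^\ast p_j)q_i^\ast q_j\Big\|,\qquad
\Big\|\sum_ip_iL^\ast q_i\Big\|^2=\Big\|\sum_{i,j}\tau(q_iq_j^\ast)p_ip_j^\ast\Big\|.
\]
In case (i), both quantities equal $\|\nu\|_2^2$. In case (ii), they are the squares of the two suprema.
\end{proof}

\subsection{K-theory}
These results are needed only for Theorem \ref{thm:classification}.
\begin{itemize}
\item[(K1)] Let $D$ be the reduced free product of countably many nuclear tracial algebras $A_i$. The inclusions identify $K_1(D)$ with $\bigoplus_iK_1(A_i)$, and $K_0(D)$ with the quotient of $\bigoplus_iK_0(A_i)$ in which the classes of the units are identified \cite{Ger1,Ger2}. (Infinite families follow by continuity.)
\item[(K2)] A reduced free product $D$ of two tracial algebras containing Haar unitaries has a unique tracial state \cite{Av} and stable rank one \cite{DHR}. So $D$ has cancellation of projections, and its unitary group is connected if $K_1(D)=0$ \cite{Ri1,Ri2}.
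\item[(K3)] Let $D$ be a reduced free product of tracial algebras, infinitely many of which contain a centered unitary. Then every $g\in K_0(D)$ with $\tau_\ast(g)>0$ is positive \cite{DR}.
\item[(K4)] Let $C$ be a unital AF algebra, and let $D$ be unital with cancellation. Every positive homomorphism $K_0(C)\to K_0(D)$ that preserves $[1]$ is induced by a unital $\ast$-homomorphism, which is unique up to approximate unitary equivalence \cite{Ell,Ro}.
\end{itemize}

\section{Flows on Free Products}\label{sec:flows}

In this section $A_1$ and $A_2$ are tracial algebras, $S$ is semicircular, and
\[
M=A_1\fr A_2\fr C^\ast(S).
\]
Let $\calA$ be the $\ast$-algebra generated by $A_1$ and $A_2$, and let $\calP$ be the $\ast$-algebra generated by $\calA$ and $S$. These are algebraic free products, so homomorphisms and derivations can be prescribed separately on $A_1$, $A_2$ and $S$.

\begin{prop}\label{prop:flow}
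Let $\zeta=-\zeta^\ast\in\calP$ and $z=z^\ast\in\calA$. Let $\delta$ be the derivation of $\calP$ with
\[
\delta x=[\zeta,x]\quad(x\in A_1),\qquad\delta\vert_{A_2}=0,\qquad\delta S=-z.
\]
Suppose $\tau\circ\delta=0$. Then there is a one-parameter group $(\alpha_t)$ of trace preserving automorphisms of $M$ such that
\[
\frac d{dt}\alpha_t(W)=\alpha_t(\delta W),\qquad W\in\calP.
\]
Each $\alpha_t$ fixes $A_2$ pointwise, and acts on $A_1$ as conjugation by a unitary $V_t$ with $\|V_t-1\|\le|t|\,\|\zeta\|$. The same holds for $M=A_1\fr A_2$, with $S$ and $z$ omitted.
\end{prop}

\begin{proof}
Fix expressions for $\zeta$ and $z$ as sums of words. Given $V\in M$ and $X\in M^\sa$, replace every letter $x\in A_1$ by $VxV^\ast$, and replace $S$ by $X$. Let $\zeta(V,X)$ be the skew-adjoint part of the first resulting element, and $z(V)$ the selfadjoint part of the second. Consider the differential equation
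\begin{equation}\label{eq:ode}
V'=\zeta(V,X)V,\qquad X'=-z(V),\qquad V_0=1,\quad X_0=S.
\end{equation}
Its right side is a polynomial map on a real Banach space, so there is a unique local solution, and it is real analytic. Since $\zeta(V,X)$ is skew-adjoint, $V_t$ is unitary. Hence $X'$ is bounded, and the solution exists for all $t\in\R$.

Let $\pi_t:\calP\to M$ be the $\ast$-homomorphism that conjugates $A_1$ by $V_t$, fixes $A_2$, and sends $S$ to $X_t$. Then $V_t'=\pi_t(\zeta)V_t$ and $X_t'=-\pi_t(z)$. So $\frac d{dt}\pi_t(W)=\pi_t(\delta W)$ holds for generators $W$, and thus for all $W\in\calP$. The function $t\mapsto\tau(\pi_t(W))$ is real analytic, and its $k$th derivative at $0$ is $\tau(\delta^kW)=0$ for $k\ge1$. Therefore $\pi_t$ preserves the trace. By (F1), it extends to an endomorphism $\alpha_t$ of $M$.

For fixed $s$, the curve $t\mapsto(\alpha_s(V_t)V_s,\alpha_s(X_t))$ solves the equations in \eqref{eq:ode} and starts at $(V_s,X_s)$. By uniqueness it equals $(V_{s+t},X_{s+t})$. Thus $\alpha_s\alpha_t=\alpha_{s+t}$, and each $\alpha_t$ is an automorphism. Finally, $\|V_t'\|=\|\alpha_t(\zeta)\|=\|\zeta\|$. The proof without $S$ is identical.
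\end{proof}

If $\zeta$ is linear in $S$, then the velocity of $S$ needed to preserve the trace is a divergence.

\begin{prop}\label{prop:divergence}
Let $\partial:\calA\to\calA\otimes\calA$ be a derivation, and suppose $z\in\calA$ satisfies
\begin{equation}\label{eq:divergence}
\tau(zx)=(\tau\otimes\tau)(\partial x),\qquad x\in\calA.
\end{equation}
Let $\delta$ be the derivation of $\calP$ with $\delta x=(\partial x)\sh S$ for $x\in\calA$ and $\delta S=-z$. Then $\tau\circ\delta=0$.
\end{prop}

\begin{proof}
Extend $\partial$ to $\calP$ by setting $\partial S=0$. We first check that \eqref{eq:divergence} holds on all of $\calP$. This algebra is spanned by $\calA$ and the words
\[
x_0y_1x_1\cdots y_kx_k,\qquad k\ge1,
\]
where the $y_i$ are centered polynomials in $S$, the $x_i$ lie in $\calA$, and $x_1,\ldots,x_{k-1}$ are centered. Any word $W$ of this form has trace zero by freeness. The word $zW$ has the same form, and $\partial W$ is a sum of tensors with at least one leg of that form. So both sides of \eqref{eq:divergence} vanish at $W$.

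Next, we have
\begin{equation}\label{eq:commutator}
\partial_S\delta=(\delta\otimes1+1\otimes\delta)\partial_S+\partial.
\end{equation}
Indeed, $\partial_S\delta-(\delta\otimes1+1\otimes\delta)\partial_S$ is a derivation which agrees with $\partial$ on $\calA$ and kills $S$.

Put $\varphi=\tau\circ\delta$. This functional is tracial. It vanishes on $\calA$ because $\tau(pSq)=0$ for $p,q\in\calA$. For $W\in\calP$, equations \eqref{eq:SD}, \eqref{eq:commutator} and \eqref{eq:divergence} give
\[
\varphi(SW)=-\tau(zW)+(\tau\otimes\tau)(\partial_S\delta W)=(\varphi\otimes\tau+\tau\otimes\varphi)(\partial_SW).
\]
Every word containing $S$ is a cyclic rotation of a word $SW$. So $\varphi=0$, by induction on the number of occurrences of $S$.
\end{proof}

\section{Absorbing a Semicircular Family}\label{sec:absorption}

\subsection{The commutative case}
We first work with the commutative algebra of a single Haar unitary $U$, and look for an approximation to the infinitesimal rotation
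\[
y\mapsto S,\qquad S\mapsto-y,
\]
where $y$ is a function of $U$. The first inequality below will give the motion of $y$, and the second will give the motion of $S$.

\begin{prop}\label{prop:kernel}
For every $\eps>0$, there are a real valued trigonometric polynomial $f$ on $\T$ and finitely many scalars $c_{ij}$, $i,j\in\Z$, with the following property. If $U$ is any Haar unitary free from $S$, and
\[
y=f(U),\qquad\xi=\sum_{i,j}c_{ij}U^iSU^j,\qquad z_0=\sum_jc_{0j}U^j-\sum_ic_{i0}U^i,
\]
then $\xi^\ast=-\xi$, and
\[
\|[\xi,y]-S\|<\eps,\qquad\|z_0-y\|<\eps.
\]
\end{prop}

\begin{proof}
If $k(\lambda,\mu)=\sum c_{ij}\lambda^i\mu^j$ is real valued and antisymmetric, then $\xi^\ast=-\xi$. By Proposition \ref{prop:norm}(ii), it suffices to choose such a $k$, and $f$, so that
\[
\sup_\lambda\int_\T\big|k(\lambda,\mu)(f(\mu)-f(\lambda))-1\big|^2\,d\mu
\quad\text{and}\quad
\sup_\lambda\Big|-2\int_\T k(\lambda,\mu)\,d\mu-f(\lambda)\Big|
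\]
are both as small as we please. (The integrand in the first quantity is symmetric in $\lambda$ and $\mu$.) Both quantities are continuous in $f$ and $k$ for the uniform norm. So it is enough to find continuous real functions $f$ and $k$, with $k$ antisymmetric.

Choose a continuous $f:\T\to[-2,2]$ that pushes Haar measure forward to $\sigma$, for example by defining $f(e^{i\theta})$ through $\sigma([-2,f(e^{i\theta})])=|\theta|/\pi$ for $|\theta|\le\pi$. For $t>0$, let
\[
k(\lambda,\mu)=\frac{f(\mu)-f(\lambda)}{(f(\mu)-f(\lambda))^2+t^2}.
\]
The density of $\sigma$ is at most $1/\pi$, so the first quantity is at most
\[
\frac1\pi\int_\R\frac{t^4}{(x^2+t^2)^2}\,dx=\frac t2.
\]
Also, $-2\int k(\lambda,\mu)\,d\mu=2\operatorname{Re}G_\sigma(f(\lambda)+it)$, where
\[
G_\sigma(\omega)=\int\frac{d\sigma(x)}{\omega-x}=\frac{\omega-\sqrt{\omega^2-4}}2.
\]
This function extends continuously to the closed upper half plane, with $2\operatorname{Re}G_\sigma(x)=x$ on $[-2,2]$. So the second quantity also tends to $0$ with $t$.
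\end{proof}

\subsection{Long words}
Let $\Gamma$ be the free group on $a$ and $b$. We view elements of $\R\Gamma$ as finitely supported functions on $\Gamma$, with the $\ell^2$-norm $\|\cdot\|_2$. Each $\kappa\in\R\Gamma$ determines a unique cocycle $D:\Gamma\to\R\Gamma$ with
\begin{equation}\label{eq:cocycle}
D_{hh'}=D_h+hD_{h'},\qquad D_a=(1-a)\kappa,\qquad D_b=0.
\end{equation}
It records the effect of conjugating $a$ and fixing $b$. We show that a very small $\kappa$ can act on one long word $w$ like the inner cocycle $h\mapsto1-h$.

\begin{prop}\label{prop:word}
For every $\eta>0$, there are $w\in\Gamma\setminus\{1\}$ and $\kappa\in\R\Gamma$ such that
\[
\|\kappa\|_2<\eta\qquad\text{and}\qquad\|D_w-(1-w)\|_2<\eta.
\]
\end{prop}

\begin{proof}
For $m\ge3$, set $n_1=m$ and $n_k=m^k-m^{k-1}$ for $2\le k\le m$. These are distinct positive integers. Define
\[
p_0=1,\qquad p_k=ab^{n_1}ab^{n_2}\cdots ab^{n_k},\qquad w=p_m,\qquad X=\sum_{k=0}^{m-1}p_k.
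\]
By \eqref{eq:cocycle}, we have $D_w=T\kappa$, where $T=X(1-a)$. We work in the group von Neumann algebra $L(\Gamma)$.

\emph{Step 1: for fixed $r$, we have $m^{-r}\tau((XX^\ast)^r)\to\frac1{r+1}\binom{2r}r$ as $m\to\infty$.} The moment $\tau((XX^\ast)^r)$ counts the solutions of
\begin{equation}\label{eq:count}
p_{k_1}p_{l_1}^{-1}\cdots p_{k_r}p_{l_r}^{-1}=1,\qquad0\le k_i,l_i<m.
\end{equation}
The exponent sum of $b$ in $p_k$ is $m^k$ for $k\ge1$, and $0$ for $k=0$. When $m>r$, uniqueness of base $m$ expansions shows that $(l_i)$ is a rearrangement of $(k_i)$ in every solution. Call $(k_i)$ \emph{separated} if the numbers $0,k_1,\ldots,k_r$ are at mutual distance at least $2$. The other tuples contribute only $O(m^{r-1})$ solutions.

If $(k_i)$ is separated, we claim that $p_{k_1},\ldots,p_{k_r}$ freely generate a free group. List the indices as $0=j_0<j_1<\cdots<j_r$. It suffices to check this for the elements
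\[
g_i=p_{j_{i-1}}^{-1}p_{j_i}=ab^{n_{j_{i-1}+1}}\cdots ab^{n_{j_i}},
\]
each of which contains at least two $b$-syllables. Nothing cancels at the junction in $g_ig_{i'}$ or $g_i^{-1}g_{i'}^{-1}$. For $i\ne i'$, the last $b$-syllables merge in $g_ig_{i'}^{-1}$. In $g_i^{-1}g_{i'}$, the initial letters $a$ cancel and the first $b$-syllables merge. The merged syllables are nontrivial because the $n_k$ are distinct. So the second letter $a$ of each $g_i$ is never cancelled, which proves the claim.

Consequently, for separated $(k_i)$, equation \eqref{eq:count} holds exactly when the pairing of equal indices is noncrossing. There are $\frac1{r+1}\binom{2r}r$ such pairings, and Step 1 follows.

The limiting moments determine the Marchenko--Pastur law on $[0,4]$, which has no atom at $0$. Hence, for every fixed $c>0$,
\begin{equation}\label{eq:smallball}
\tau\big(1_{[0,c]}(XX^\ast)\big)\to0\qquad\text{as }m\to\infty.
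\end{equation}

\emph{Step 2: for fixed $R>0$, the projection $q=1_{[0,R^2]}(TT^\ast)$ satisfies $\tau(q)\to0$.} For $t>0$, let $e=1_{[0,t]}(|1-a|)$. The kernel projection $q'$ of $eX^\ast$ has trace at least $1-\tau(e)$. A vector $\omega$ in the range of $q\wedge q'$ satisfies
\[
t\|X^\ast\omega\|\le\|(1-a^\ast)X^\ast\omega\|\le R\|\omega\|.
\]
So $q\wedge q'$ has zero meet with $1_{(R^2/t^2,\infty)}(XX^\ast)$, and
\[
\tau(q)\le\tau(e)+\tau\big(1_{[0,R^2/t^2]}(XX^\ast)\big).
\]
Let $m\to\infty$ using \eqref{eq:smallball}, and then let $t\to0$. This proves Step 2.

Now put $\kappa=T^\ast(TT^\ast)^{-1}(1-q)(1-w)\in L(\Gamma)$, with the inverse taken on the range of $1-q$. Then
\[
\|\kappa\|_2\le2/R,\qquad\|T\kappa-(1-w)\|_2=\|q(1-w)\|_2\le2\tau(q)^{1/2}.
\]
Choose $R$ and then $m$ so that both bounds are less than $\eta$. Since $T$ has real coefficients, we may replace the coefficients of $\kappa$ by their real parts. A sufficiently large finite truncation then lies in $\R\Gamma$ and still satisfies both inequalities.
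\end{proof}

\subsection{The free product case}

\begin{defn}
Let $A_1$ and $A_2$ be subalgebras of a tracial algebra $M$. An automorphism of $M$ is \emph{$\eps$-small} if it preserves the trace, fixes $A_2$ pointwise, and acts on $A_1$ as conjugation by a unitary $V\in M$ with $\|V-1\|<\eps$.
\end{defn}

\begin{prop}\label{prop:step}
Let $a\in A_1$ and $b\in A_2$ be Haar unitaries, and let $M=A_1\fr A_2\fr C^\ast(S)$. For every $\eps>0$, there are an $\eps$-small automorphism $\alpha$ of $M$ and an element $y\in C^\ast(a,b)$ such that
\[
\|\alpha(y)-S\|<\eps.
\]
\end{prop}

\begin{proof}
The unitaries $a$ and $b$ generate a free group $\Gamma$, on which $\tau$ is the canonical trace. Take $f$ and $(c_{ij})$ from Proposition \ref{prop:kernel}, with tolerance $\eps/4$. Let $\eta>0$, and take $w$, $\kappa$ and $D$ from Proposition \ref{prop:word}. Below, implied constants depend only on $f$ and $(c_{ij})$, and in particular not on $\eta$ or $w$.

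Define $y$, $\xi$ and $z_0$ as in Proposition \ref{prop:kernel}, using the Haar unitary $U=w$. For $\nu\in\R\Gamma$, put
\[
\langle\nu\rangle=\sum_g\nu(g)\,g\xi g^{-1}.
\]
This element is skew-adjoint, and Proposition \ref{prop:norm}(i) gives
\begin{equation}\label{eq:bracket}
\|\langle\nu\rangle\|\le2\|\nu\|_2\sum_{i,j}|c_{ij}|.
\end{equation}
Let
\[
K=\sum_{g,i,j}\kappa(g)c_{ij}\;gw^i\otimes w^jg^{-1},\qquad\zeta=K\sh S=\langle\kappa\rangle.
\]
Let $\partial:\calA\to\calA\otimes\calA$ be the derivation with $\partial x=Kx-xK$ on $A_1$ and $\partial=0$ on $A_2$. For $h\in\Gamma$, we have
\begin{equation}\label{eq:partial_h}
\partial h=\sum_{g,i,j}D_h(g)c_{ij}\;gw^i\otimes w^jg^{-1}h.
\end{equation}
Indeed this holds for $h=a$ and $h=b$, and both sides obey the Leibniz rule by \eqref{eq:cocycle}.

\emph{The divergence of $\partial$.} When $\tau\otimes\tau$ is applied to \eqref{eq:partial_h}, only the terms with $g=w^{-i}$ and $h=w^{-i-j}$ survive. So \eqref{eq:divergence} holds for $x\in\C\Gamma$, with
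\begin{equation}\label{eq:z}
z=\sum_{i,j}c_{ij}\,D_{w^{-i-j}}(w^{-i})\,w^{i+j}.
\end{equation}
We claim it holds on all of $\calA$. Let $x=x_1\cdots x_r$ be a reduced word with letters in $A_1$ and $A_2$. Both sides of \eqref{eq:divergence} are linear combinations of products of numbers
\[
\tau(x_1\cdots x_l\,g)\quad\text{and}\quad\tau(g\,x_{l+1}\cdots x_r),
\]
where $g$ runs over a fixed finite subset of $\Gamma$. By (F4), these numbers depend on a letter $x_i\in A_1$ only through finitely many Fourier coefficients $\tau(x_ia^{-n})$, and similarly for letters in $A_2$. So neither side changes if we replace each letter $x_i\in A_1$ by
\[
\sum_{0<|n|\le N}\tau(x_ia^{-n})a^n,
\]
and each letter in $A_2$ by the corresponding polynomial in $b$, with $N$ large. The new word lies in $\C\Gamma$, which proves the claim.

Let $\delta$ be the derivation of Proposition \ref{prop:divergence}, so that $\tau\circ\delta=0$. It is given by $[\zeta,\cdot]$ on $A_1$, and it vanishes on $A_2$. Because $\zeta$ is skew-adjoint, $\delta$ commutes with the adjoint on $\calA$. Also $\tau(zx)=\tau(S\,\delta x)$ for $x\in\calA$, by \eqref{eq:divergence}. Hence $z=z^\ast$, and Proposition \ref{prop:flow} provides a flow $(\alpha_t)$.

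\emph{The motion of $y$ and $S$.} The map $E_h=D_h-(1-h)$ is a cocycle with $\|E_w\|_2<\eta$. Hence $\|E_{w^n}\|_2\le|n|\eta$ for all $n\in\Z$. By \eqref{eq:partial_h},
\[
\delta(w^n)=\langle D_{w^n}\rangle w^n=[\xi,w^n]+\langle E_{w^n}\rangle w^n.
\]
Together with \eqref{eq:bracket}, this gives $\|\delta y-[\xi,y]\|=O(\eta)$. Next, the function $1-w^{-i-j}$ takes the value $1_{\{i=0\}}-1_{\{j=0\}}$ at $w^{-i}$. So \eqref{eq:z} becomes
\[
z=z_0+\sum_{i,j}c_{ij}\,E_{w^{-i-j}}(w^{-i})\,w^{i+j},
\]
and $\|z-z_0\|=O(\eta)$. Finally, $\|\zeta\|=O(\eta)$ by \eqref{eq:bracket}. For sufficiently small $\eta$, we therefore have
\[
\|\delta y-S\|<\eps/2,\qquad\|\delta S+y\|<\eps/2,\qquad\|\zeta\|<\eps/2.
\]

The automorphism $\alpha=\alpha_{\pi/2}$ is then $\eps$-small. The path $t\mapsto\alpha_t(y\sin t+S\cos t)$, $0\le t\le\pi/2$, runs from $S$ to $\alpha(y)$, and its derivative is
\[
\alpha_t\big((\delta y-S)\sin t+(\delta S+y)\cos t\big).
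\]
Since $\alpha_t$ is isometric, integrating gives $\|\alpha(y)-S\|\le\|\delta y-S\|+\|\delta S+y\|<\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $A=A_1\fr A_2\subseteq M$, and let $S_1,S_2,\ldots$ be the generators of $\calS_d$. We use two observations. First, if automorphisms $\alpha$ and $\beta$ act on $A_1$ by unitaries $V$ and $W$, then $\alpha\beta$ acts by $\alpha(W)V$, and
\begin{equation}\label{eq:compose}
\|\alpha(W)V-V\|=\|W-1\|.
\end{equation}
Second, for fixed $x\in A$, the distance $\|\beta(x)-x\|$ tends to $0$ with $\gamma$, uniformly over all $\gamma$-small automorphisms $\beta$.

We claim that for every $x\in M$ and $\gamma>0$, there is a $\gamma$-small automorphism $\beta$ with
\begin{equation}\label{eq:claim}
\operatorname{dist}(x,\beta(A))<\gamma.
\end{equation}
We may assume that $x=Q(S_1,\ldots,S_l)$, where $Q$ is a noncommutative polynomial with coefficients in $A$. Fix $\gamma'>0$. For $j=1,\ldots,l$ in turn, apply Proposition \ref{prop:step} with $S=S_j$, and with $A_2$ replaced by the C*-algebra generated by $A_2$ and all $S_i$, $i\ne j$. This gives $y_j\in A$, and an automorphism $\beta_j$ which fixes each $S_i$, $i\ne j$, such that $\|\beta_j(y_j)-S_j\|<\gamma'$. We can take each $\beta_j$ as small as we like, after $y_1,\ldots,y_{j-1}$ are known. So we can arrange that $\beta=\beta_1\cdots\beta_l$ is $\gamma'$-small, and that $\beta_{j+1}\cdots\beta_l$ moves $y_j$ by less than $\gamma'$. Since $\beta_1\cdots\beta_{j-1}$ fixes $S_j$, we get $\|\beta(y_j)-S_j\|<2\gamma'$. Hence $\beta(Q(y_1,\ldots,y_l))\to x$ as $\gamma'\to0$, which proves the claim.

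Let $(x_k)$ be a dense sequence in $M$ in which every term is repeated infinitely often. Starting with $\theta_0=\mathrm{id}$, we choose $\eps_k$-small automorphisms $\beta_k$ and elements $a_k\in A$ so that $\theta_k=\theta_{k-1}\beta_k$ satisfies
\[
\|\theta_k(a_k)-x_k\|<2^{-k}.
\]
This is possible by \eqref{eq:claim}, applied to $\theta_{k-1}^{-1}(x_k)$. We take $\eps_k<2^{-k}\eps$ so small that $\|\beta_k(a_j)-a_j\|<2^{-k}$ for all $j<k$.

By \eqref{eq:compose}, the unitaries that implement $\theta_k$ on $A_1$ converge to a unitary $V$ with $\|V-1\|<\eps$. Therefore $\theta_k\vert_A$ converges pointwise to a trace preserving embedding $\theta:A\to M$, which conjugates $A_1$ by $V$ and fixes $A_2$. For every $k$,
\[
\|\theta(a_k)-x_k\|\le2^{-k}+\sum_{j>k}\|\beta_j(a_k)-a_k\|\le2^{1-k}.
\]
So the closed subalgebra $\theta(A)$ is dense in $M$, and $\theta$ is onto.
\end{proof}

Corollary \ref{cor:semicircular} follows, because $\calS_1$ contains the Haar unitary $v(s_1)$ and $\calS_2\fr\calS_d=\calS_{2+d}$.

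\begin{proof}[Proof of Corollary \ref{cor:peano}]
Identify $\calS_2$ with $\calS_d$ by Corollary \ref{cor:semicircular}. Lift the $d$ generators of $\calS_d$ through the quotient map $C(K_2)\to\calS_2$ to selfadjoint elements of norm at most $2$. These are the coordinates of $F$. Define $G$ symmetrically. By (F1), evaluation at any free semicircular family in a tracial algebra factors through a trace preserving embedding of $\calS_2$ or $\calS_d$, and the stated identities hold in those algebras.
\end{proof}

\section{Connection to Classification}\label{sec:classification}

Theorem \ref{thm:main} lets us adjoin infinitely many semicircular generators for free. We now use them to move K-theory from one free factor to another. If $v$ generates a free factor $C(\T)$, then $v\mapsto vu$ defines an automorphism for every unitary $u$ in the complementary factor. We need an approximate version of this for an interval.

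\begin{prop}\label{prop:nielsen}
Let $P$ be a tracial algebra, let $M=C^\ast(s)\fr P$ with $s$ semicircular, and let $v=v(s)$. Suppose $u\in P$ is a unitary connected to $1$. For every $\eps>0$, there are an automorphism $\theta$ of $M$ that fixes $P$ pointwise, and a scalar $\lambda\in\T$, such that
\[
\|\theta(v)-\lambda vu\|<\eps.
\]
\end{prop}

\begin{proof}
Up to a scalar, $u$ is a product of exponentials $e^{iy}$ with $y\in P$ selfadjoint and centered. By composing automorphisms, we may assume $u=e^{iy}$. Put $P_k=v^kPv^{-k}$ and $y_k=v^kyv^{-k}$. For $n\ge1$, let
\[
\zeta=i\sum_{j=1}^n\frac{n+1-j}n\,y_j,
\]
and let $\delta$ be the derivation equal to $[\zeta,\cdot]$ on $C^\ast(s)$ and to $0$ on $P$.

We check that $\tau\circ\delta=0$. It is equivalent to check this for $\delta'=[\zeta,\cdot]-\delta$, which vanishes on $C^\ast(s)$ and equals $[\zeta,\cdot]$ on $P$. For a word $W$, the number $\tau(\delta'W)$ is weak-$\ast$ continuous in each letter from $C^\ast(s)$. So we may assume these letters are powers of $v$. Then $W=W_0v^l$, with $W_0$ in the algebra generated by the $P_k$, and $\delta'$ preserves that algebra. If $l\ne0$, then $\tau(\delta'W)=0$, because multiplying $v$ by a unimodular scalar changes neither the $P_k$ nor the joint distribution of $v$ and $P$. Suppose $l=0$. The $P_k$ are free by (F3). On $W_0$, the derivation $\delta'$ is a finite linear combination of derivations which equal $[iy_{k+j},\cdot]$ on a single $P_k$, where $j\ge1$, and vanish on the other $P_{k'}$. Each of these is the derivative of a family of partial conjugations. By (F2), its range is annihilated by $\tau$.

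Proposition \ref{prop:flow} now gives a flow $(\alpha_t)$ that fixes $P$. We have
\[
\delta v=(\zeta-v\zeta v^\ast)v=ivy-\frac in\sum_{j=2}^{n+1}y_jv,
\]
so $\|\delta v-ivy\|\le3\|y\|/\sqrt n$ by (F5). The derivative of $\alpha_t(v)e^{-ity}$ is $\alpha_t(\delta v-ivy)e^{-ity}$. Hence $\|\alpha_1(v)-ve^{iy}\|\le3\|y\|/\sqrt n$, and we take $\theta=\alpha_1$ with $n$ large.
\end{proof}

\begin{prop}\label{prop:AF}
Let $N$ and $N'$ be reduced free products of countable, possibly empty, families $(A_i)_{i\in I}$ and $(A'_j)_{j\in J}$ of tracial AF algebras. Let
\[
M=N\fr\calS_\infty,\qquad M'=N'\fr\calS_\infty.
\]
If there is an isomorphism $\gamma:K_0(M)\to K_0(M')$ that preserves $[1]$ and $\tau_\ast$, then there is a trace preserving $\ast$-isomorphism $M\cong M'$.
\end{prop}

\begin{proof}
In this proof, ``generator" means one of the standard semicircular generators of $\calS_\infty$.

\emph{Step 1: embeddings in both directions.} Partition the generators of $M'$ into two infinite sets $T'_0$ and $T'_1$ and a family $(t'_i)_{i\in I}$. Let $P'=C^\ast(N',T'_0)$. By (K1), the inclusion identifies $K_0(P')$ with $K_0(M')$. By (K3) and faithfulness of the trace on $A_i$, the map $K_0(A_i)\to K_0(P')$ induced by $\gamma$ is positive. By (K2) and (K4), it comes from a unital $\ast$-homomorphism $\varphi_i:A_i\to P'$. This map preserves the trace, since traces on AF algebras are determined on projections.

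Define $\varphi:M\to M'$ by
\[
\varphi(x)=v(t'_i)\varphi_i(x)v(t'_i)^\ast,\qquad x\in A_i,
\]
and by sending the generators of $M$ bijectively onto $T'_1$. The images of the free factors of $M$ are free by (F3). So $\varphi$ is a well defined trace preserving embedding, and it induces $\gamma$ by (K1). In the same way, partition the generators of $M$ into $T_0$, $T_1$ and $(t_j)_{j\in J}$, and construct $\psi:M'\to M$ inducing $\gamma^{-1}$.

\emph{Step 2: $\psi\varphi$ is a pointwise limit of automorphisms.} Let $r_i=\psi(t'_i)$, and let $P$ be the C*-algebra generated by $N$, $T_0$, the $t_j$ and $\psi(T'_0)$. Then $\psi(P')\subseteq P$. The $r_i$, the elements of $\psi(T'_1)$, and the generators lying in $P$ form three disjoint sets of generators of $M$. For $x\in A_i$,
\begin{equation}\label{eq:composite}
\psi\varphi(x)=v(r_i)\,\psi\varphi_i(x)\,v(r_i)^\ast.
\end{equation}

Fix a finite set $I_0\subseteq I$, finite subsets $F_i\subseteq A_i$ for $i\in I_0$, and a finite set $F$ of generators of $M$. It suffices to approximate $\psi\varphi$ on these sets. The map $\psi\varphi_i:A_i\to P$ agrees on $K_0$ with the inclusion. By (K4), there is a unitary $u_i\in P$ such that $u_ixu_i^\ast$ is as close as we like to $\psi\varphi_i(x)$, for $x\in F_i$. By (K1) and (K2), each $u_i$ is connected to $1$. We choose three automorphisms of $M$.
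\begin{itemize}
\item The automorphism $\theta_1$ fixes $N$, permutes the generators, and agrees with $\psi\varphi$ on $F$.
\item The automorphism $\theta_2$ conjugates $A_i$ by $v(r_i)$ for $i\in I_0$, and fixes all other free factors. It exists by (F2).
\item The automorphism $\theta_3$ fixes $N$ and every generator other than the $r_i$, $i\in I_0$. It sends each $v(r_i)$, $i\in I_0$, as close as we like to a unimodular multiple of $v(r_i)u_i$. It is obtained by applying Proposition \ref{prop:nielsen} once for each $i\in I_0$.
\end{itemize}
Since $\psi\varphi(F)\subseteq\psi(T'_1)$, the composite $\theta_3\theta_2\theta_1$ agrees with $\psi\varphi$ on $F$. It sends $x\in F_i$ to $\theta_3(v(r_i))\,x\,\theta_3(v(r_i))^\ast$, which is close to \eqref{eq:composite}. This proves Step 2. By symmetry, $\varphi\psi$ is also a pointwise limit of automorphisms.

\emph{Step 3: intertwining.} Call a map a \emph{version} of $\varphi$ if it has the form $\beta\varphi\alpha$ with $\alpha$ and $\beta$ automorphisms, and similarly for $\psi$. Given such a version and a finite set $X\subseteq M$, choose an automorphism $\theta$ close to $\psi\varphi$ on $\alpha(X)$. Then $\alpha^{-1}\theta^{-1}\psi\beta^{-1}$ is a version of $\psi$ whose composite with $\beta\varphi\alpha$ is close to the identity on $X$. The same holds with the roles reversed.

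So we can recursively choose versions $\Phi_k$ of $\varphi$ and $\Psi_k$ of $\psi$, and increasing finite sets $X_k\subseteq M$ and $Y_k\subseteq M'$ with dense unions, such that $\Phi_k(X_k)\subseteq Y_k$, $\Psi_k(Y_k)\subseteq X_{k+1}$, and
\[
\|\Psi_k\Phi_k(x)-x\|<2^{-k}\quad(x\in X_k),\qquad\|\Phi_{k+1}\Psi_k(y)-y\|<2^{-k}\quad(y\in Y_k).
\]
Then $\|\Phi_{k+1}(x)-\Phi_k(x)\|<2^{1-k}$ on $X_k$, and similarly for the $\Psi_k$. The two sequences converge pointwise to mutually inverse $\ast$-isomorphisms. These preserve the trace, which is unique by (K2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
By (K2), any isomorphism $A\cong B$ preserves the trace, so the conditions are necessary.

Conversely, suppose the invariants agree. By (K1), the group $K_1(A)$ is free abelian, and its rank $n\in\{0,1,\ldots,\infty\}$ is the number of circle factors of $A$. So $B$ also has $n$ circle factors. Let $N$ and $N'$ be the reduced free products of the AF factors of $A$ and $B$. Each interval factor is isomorphic to $\calS_1$ as a tracial algebra. Both $A$ and $B$ are reduced free products of two algebras containing Haar unitaries, so Theorem \ref{thm:main} gives
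\[
A\cong C^\ast_r(\F_n)\fr N\fr\calS_\infty,\qquad B\cong C^\ast_r(\F_n)\fr N'\fr\calS_\infty.
\]
By (K1), intervals and circles do not affect $(K_0,[1],\tau_\ast)$. Proposition \ref{prop:AF} therefore gives a trace preserving isomorphism $N\fr\calS_\infty\cong N'\fr\calS_\infty$. Taking its reduced free product with the identity of $C^\ast_r(\F_n)$ shows that $A\cong B$.
\end{proof}

\begin{eg}\label{eg:uhf}
Let $p,q\ge2$ be coprime integers. By (K1), the trace identifies
\[
K_0(M_{p^\infty}\fr M_{q^\infty})=\big(\Z[1/p]\oplus\Z[1/q]\big)/\Z(1,-1)
\]
with $\Z[1/p]+\Z[1/q]=\Z[1/pq]$. Infinite dimensional UHF algebras contain Haar unitaries, so Theorem \ref{thm:classification} gives
\[
M_{p^\infty}\fr M_{q^\infty}\cong M_{(pq)^\infty}\fr C([0,1]).
\]
In particular,
\[
M_{6^\infty}\fr M_{5^\infty}\cong M_{2^\infty}\fr M_{15^\infty},
\]
although no two of these four simple free factors are isomorphic.
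\end{eg}

\end{document}
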